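\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\def\ee{\mathrm{e}}
\def\sm{\setminus}
\numberwithin{equation}{section}

\begin{document}

\title[Perfect matchings in pseudorandom hypergraphs]{Perfect matchings in pseudorandom hypergraphs, or a local--global principle for transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local--global principle for perfect matchings in sparse hypergraphs. Let $H$ be a nearly $d$-regular $k$-uniform expander on $n$ vertices, where $d$ may be an arbitrarily small power of $n$, and suppose that every approximate character of $H$ is close to a true one. Then $H$ has a perfect matching if and only if the equations for one are soluble in the integers, and in that case it has $((1+o(1))d/\ee^{k-1})^{n/k}$ of them. This gives a deterministic pseudorandomness condition for perfect matchings at every polynomial density. Special cases include the growth rates for toroidal semiqueens and queens, and the Hall--Paige conjecture for large groups. The proof is a circle method applied to the square root of a counting function, with entropy in place of minor arc estimates.
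\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H=(V,E)$ be a $k$-uniform hypergraph on $n$ vertices, in which each vertex lies in about $d$ edges and each pair of vertices lies in far fewer. We want to decide whether $H$ has a perfect matching and, if so, to count its perfect matchings.

Several old problems take this form. The cells of a Latin square are the edges of a $3$-uniform hypergraph on its rows, columns and symbols, whose perfect matchings are the transversals. For the cyclic square of odd order $N$ these correspond to additive triples of bijections, which Eberhard, Manners and Mrazovi\'c~\cite{EMM19} counted by a circle method. In particular there are $((1+o(1))N/\ee^2)^N$ transversals. The toroidal queens problem, which they raised as the next case, has $k=4$. Common transversals of orthogonal Latin squares and parallel classes of Steiner systems are further examples.

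By the theorem of Frankl, R\"odl~\cite{FR85} and Pippenger, every such $H$ has a matching which covers all but $o(n)$ vertices. The remaining vertices may be obstructed by arithmetic. For $\chi\colon V\to\C$ and $X\subset V$ write $\chi(X)=\prod_{v\in X}\chi(v)$, and call $\chi\colon V\to S^1$ a \emph{character} of $H$ if $\chi(e)=1$ for every edge $e$. A perfect matching can exist only if
\begin{equation}\label{local}
\chi(V)=1\quad\text{for every character }\chi.
\end{equation}
By duality, \eqref{local} says that $1_V$ lies in the lattice $\Lambda\subset\Z^V$ generated by the indicator vectors of the edges. This is the condition which fails for cyclic squares of even order.

\begin{question}\label{question}
For which hypergraphs is \eqref{local} sufficient?
\end{question}

Keevash~\cite{Kee18} asked for a general theorem giving perfect matchings in sparse design-like hypergraphs. Ehard, Glock and Joos~\cite{EGJ20} describe the search for deterministic pseudorandomness conditions as wide open. The answers known so far concern particular families. Random hypergraphs were treated in \cite{CFMR96,JKV08}, designs by Keevash~\cite{Kee14}, random Steiner triple systems by Kwan~\cite{Kwa20}, large group tables in \cite{EMM22,MP25}, quasirandom Latin squares in \cite{EMM23}, and toroidal queens by Bowtell and Keevash~\cite{BK21}. Pseudorandomness conditions for denser hypergraphs are due to Lenz and Mubayi~\cite{LM16} and H\`an, Han and Morris~\cite{HHM22}. Kuperberg, Lovett and Peled~\cite{KLP17} proved a local--global principle for covering each vertex a large number of times. Finally, Montgomery~\cite{Mon23} used approximate algebraic structure to show that every large Latin square has a partial transversal missing only one cell.

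We answer Question~\ref{question} for expanders whose approximate algebraic structure is accounted for by their characters. Write $d(x,y)$ for the number of edges containing $x$ and $y$, and put
\[
(Pf)(x)=\frac1{(k-1)d}\sum_{y\ne x}d(x,y)f(y).
\]
Call $H$ an \emph{$(n,d,c)$-expander} if $d>0$, every degree is $(1\pm n^{-c})d$, and
\begin{equation}\label{expander}
\|Pf\|_2\le c^{-1}\|f\|_1+n^{-c}\|f\|_2\qquad\text{for all }f\colon V\to\R,
\end{equation}
where norms use the uniform probability measure on $V$. For regular $H$ this holds if the nontrivial eigenvalues of $P$ have modulus at most $n^{-c}$. If $H$ is also $k$-partite and $c\le1/k$, it is enough to check this on functions with mean zero on each part. Thus all Latin squares, sets of $k-2$ orthogonal Latin squares and Steiner systems $S(2,k,n)$ are expanders.

Call $H$ \emph{$\eps$-stable} if for every $\chi\colon V\to S^1$ with $\E_{e\in E}|\chi(e)-1|\le n^{-\eps}$ there is a character $\chi_0$ with $\|\chi-\chi_0\|_2\le\eps$. This property gets stronger as $\eps$ decreases.

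\begin{theorem}\label{main}
For all $k\ge2$ and $c>0$ there is $\eps>0$ such that the following holds for large $n$. An $\eps$-stable $k$-uniform $(n,d,c)$-expander has a perfect matching if and only if it satisfies \eqref{local}. In that case the number of perfect matchings is
\begin{equation}\label{count}
\left((1\pm n^{-\eps})\,\frac{d}{\ee^{k-1}}\right)^{n/k}.
\end{equation}
\end{theorem}

The count is the one predicted by supposing that $n/k$ random edges cover $V$ with probability about $n!/n^n$. Note that we assume no symmetry and no supply of small configurations. A random hypergraph with $d=o(n^{k/2-1})$ typically does not contain even two distinct matchings of bounded size with the same vertex set, so the usual absorbers are unavailable.

The simplest stable hypergraphs are those with no arithmetic structure, and for this a weak condition on sets of linear size is enough.

\begin{corollary}\label{pseudo}
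For all $k\ge2$ and $c>0$ there is $\eta>0$ such that the following holds for large $n$ divisible by $k$. Let $H$ be a $k$-uniform $(n,d,c)$-expander. Suppose that whenever $|X|,|Y|\ge\eta n$, at least $n^{-\eta}|E|$ edges have the form $\{x_1,\dots,x_{k-1},y\}$ with $x_i\in X$ and $y\in Y$. Then $H$ has $((1+o(1))d/\ee^{k-1})^{n/k}$ perfect matchings.
\end{corollary}

For instance, every large quasirandom Steiner system $S(2,k,n)$ with $k\mid n$ has a parallel class. At the structured extreme we have linear systems in bijections, of any complexity.

\begin{corollary}\label{linear}
Fix $k\ge3$. Let $G$ be an abelian group of order $N$, and let $\Gamma\le G^k$ project onto every pair of coordinates. The number of $k$-tuples of bijections $\pi_i\colon\{1,\dots,N\}\to G$ with $(\pi_1(j),\dots,\pi_k(j))\in\Gamma$ for all $j$ is
\[
N!\left((1+o(1))\frac{|\Gamma|}{N\ee^{k-1}}\right)^N,
\]
unless there are polynomials $Q_i\colon G\to\R/\Z$ of degree at most $k-2$ with $\sum_iQ_i(x_i)=0$ on $\Gamma$ and $\sum_i\sum_{x\in G}Q_i(x)\ne0$, in which case it is zero.
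\end{corollary}

This contains the growth rates found in \cite{EMM19} and \cite{BK21}. The Hall--Paige conjecture for large groups is another special case of Theorem~\ref{main}: see Remark~\ref{hp}.

Stability cannot be dropped. For even $N\ge4$, take the tripartite hypergraph of triples in $(\Z/N\Z)^3$ with sum $0$, and add the edge $(0,0,1)$. The new edge removes the obstruction to \eqref{local}. But the vertices sum to $N/2$, so there is still no perfect matching.

Three limitations should be stated. Not every Latin square is stable, so we do not prove Ryser's conjecture that those of odd order have transversals. The hypergraphs whose perfect matchings are designs fail \eqref{expander}, so we do not recover \cite{Kee14}. Also, \eqref{count} is less precise than the asymptotic of \cite{EMM19} for the cyclic square.

\emph{Notation.} For $X\subset V$, let $E(X)$ be the set of edges inside $X$ and $Z(X)$ the number of matchings with vertex set exactly $X$. We write $V(M)$ for the vertex set of a matching $M$, and $|\cdot|_p$ for unnormalized $\ell^p$ norms. A \emph{$p$-random} subset contains each element independently with probability $p$.

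\section{Outline of the proof}\label{outline}

The circle method of \cite{EMM19} bounds Fourier coefficients one family at a time, which requires detailed knowledge of the hypergraph. We begin instead with a set $U$, containing almost all vertices, which has nearly as many perfect matchings as entropy allows. Such a set turns out to be very flexible, and we adjust it a few vertices at a time until $U=V$. Each adjustment costs a polynomial factor in $Z(U)$.

\subsection{Preliminaries}

From now until the end of the proof of Theorem~\ref{main}, $H$ is an $\eps$-stable $(n,d,c)$-expander. We may assume $c\le1/3$, and we put $\beta=n^{-c}$. Implied constants may depend on $k$, $c$ and the parameters of the statement being proved, but not on $\eps$. We take $\eps$ small in terms of these parameters, and then $n$ large. A quantity is \emph{negligible} if it is $O(n^{-\delta})$ for a constant $\delta>0$ which likewise does not depend on $\eps$.

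Applying \eqref{expander} to the indicator of a vertex gives
\begin{equation}\label{codegree}
d(x,y)=O(\beta d)\qquad(x\ne y).
\end{equation}
In particular $d\to\infty$. We call a set $T\subset V$ \emph{null} if $1_T\in\Lambda$, so that $\chi(T)=1$ for all characters $\chi$. We call $U\subset V$ \emph{$\alpha$-rich} if
\[
|V\sm U|\le n^{1-\alpha}\qquad\text{and}\qquad \log Z(U)\ge\frac nk\log\frac d{\ee^{k-1}}-n^{1-\alpha}.
\]
A random set $T\subset V$ is \emph{$s$-diffuse} if $|T|\le s$ always, and
\[
\sum_x\PP(x\in T)^2\le\frac sn,\qquad\sum_x\max_{y\ne x}\PP(x,y\in T)\le n^{-c/4}.
\]
By Cauchy--Schwarz, such a set satisfies
\begin{equation}\label{sample}
\E\sum_{x\in T}|f(x)|\le\sqrt s\,\|f\|_2\qquad\text{for all }f\colon V\to\C.
\end{equation}
In particular it avoids any given set of at most $n/(4s)$ vertices with probability at least $1/2$.

\subsection{The four steps}

The starting point comes from the random greedy algorithm, in Section~\ref{sec:counting}.

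\begin{proposition}\label{start}
There is an $a$-rich set, for some $a=a(k,c)>0$.
\end{proposition}

The main step, in Section~\ref{sec:major}, is that characters are the only obstruction to removing a few well-spread vertices from a rich set.

\begin{proposition}\label{remove}
Let $\alpha>0$ and $s\ge1$. If $U$ is $\alpha$-rich and $T$ is an $s$-diffuse random null subset of $U$, then $Z(U\sm T)\ge n^{-O(1)}Z(U)$ for some value of $T$.
\end{proposition}

We also need to insert specified vertices. In Section~\ref{sec:insert} we use expansion to reduce this to removing well-spread ones.

\begin{proposition}\label{insert}
Let $\alpha>0$ and $b\ge k$. Suppose that $U\ne V$ is $\alpha$-rich and that $V\sm U$ is partitioned into null sets of size at most $b$, called blocks. Then $Z(U\cup B)\ge n^{-O(1)}Z(U)$ for some nonempty union $B$ of blocks.
\end{proposition}

To split the uncovered vertices into blocks we start from an integer solution, as in \cite{Kee14}. We can afford only a sublinear number of adjustments, so we need the following result, proved in Section~\ref{sec:short}.

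\begin{proposition}\label{short}
For every $a>0$ there is $a'=a'(k,c,a)>0$ such that every $u\in\Lambda$ with $|u|_1\le n^{1-a}$ is a sum of at most $n^{1-a'}$ vectors $\pm1_e$ with $e\in E$.
\end{proposition}

\section{Counting almost perfect matchings}\label{sec:counting}

Both arguments in this section are versions of standard ones. For the first, compare \cite{BB19}.

\begin{proof}[Proof of Proposition~\ref{start}]
Choose edges one at a time, each uniformly among those disjoint from its predecessors. After $i$ steps a proportion $p_i=1-ki/n$ of the vertices is uncovered. For any $v\in V$, let $d_i(v)$ count the edges $e\ni v$ for which all of $e\sm\{v\}$ is then uncovered. Let $K\ge k+1$ be a large constant, and put
\[
x_i(v)=\frac{d_i(v)}{dp_i^{k-1}},\qquad\xi_i=\beta^{1/3}p_i^{-K},\qquad p_*=\beta^{1/(6K)}.
\]
Let $m$ be the last index with $p_m\ge p_*$, so that $\xi_m\le\beta^{1/6}$. We claim that with probability $1-o(1)$ we have $|x_i(v)-1|\le\xi_i$ for all $v$ and all $i\le m$.

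Stop the process when this first fails. Until then there are $(1\pm\xi_i)ndp_i^k/k$ choices for the next edge. By \eqref{codegree}, it meets a given set of $k-1$ uncovered vertices with probability $(1+O(\xi_i))k(k-1)/(np_i)$. Since
\[
(p_{i+1}/p_i)^{k-1}=1-k(k-1)/(np_i)+O((np_i)^{-2}),
\]
the conditional mean of $x_{i+1}(v)-x_i(v)$ is $O(\xi_i/(np_i))$, with a constant independent of $K$. As $\sum_{j<i}\xi_j/(np_j)\le\xi_i/K$, these means total at most $\xi_i/3$ in modulus if $K$ is large.

By \eqref{codegree} each increment is $O(\beta p_*^{-k})$, and its conditional mean modulus is $O(1/(np_*))$. So the total conditional variance is $O(\beta p_*^{-k-1})$. Freedman's inequality~\cite{Fre75} states that a martingale with increments at most $A$ and total conditional variance at most $\sigma^2$ ever deviates by $t$ with probability at most $2\exp(-t^2/(2\sigma^2+2At))$. Hence the martingale part of $x_i(v)$ deviates by $\beta^{1/3}/3$ with probability $\exp(-\Omega(\beta^{-1/6}))$. Since $|x_0(v)-1|\le\beta$, a union bound over $v$ proves the claim.

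Each successful run has probability at most $\prod_{i<m}((1-\xi_i)ndp_i^k/k)^{-1}$, and $\prod_{i<m}(np_i/k)\ge m!$. So the number of matchings of size $m$ is at least
\[
\frac12\prod_{i<m}(1-\xi_i)dp_i^{k-1}\ge d^m\exp\left(-(k-1)n/k-O(\beta^{1/6}n)\right).
\]
Each leaves $np_m=O(p_*n)$ vertices uncovered, and there are at most $n^{np_m}$ possibilities for the uncovered set. The most popular vertex set is therefore $a$-rich for any fixed $a<c/(6K)$.
\end{proof}

The next lemma is the entropy bound of Radhakrishnan~\cite{Rad97} and Luria~\cite{Lur17}, with a term recording how unevenly the edges are used. The idea that a nearly maximal count forces even use is central to the work of Johansson, Kahn and Vu~\cite{JKV08}.

\begin{lemma}\label{entropy}
Suppose $Z(X)>0$ and $2^{-k}d\le D\le d$. For $e\in E(X)$ put $a_e(X)=DZ(X\sm e)/Z(X)$. Then
\[
\log Z(X)\le\frac{|X|}k\log\frac D{\ee^{k-1}}+\frac{|E(X)|}D-\frac{|X|}k-\frac1{10D}\sum_{e\in E(X)}\min\{1,(a_e(X)-1)^2\}+O(\beta^{1/k}n).
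\]
\end{lemma}

\begin{proof}
Let $M$ be a uniformly random perfect matching of $X$, so that $\PP(e\in M)=a_e/D$, and let $M(v)$ be its edge at $v$. Let $q_e$ be the point of $[1/2,2]$ nearest to $a_e$, and let $q(v)$ be the sum of $q_e$ over $e\in E(X)$ containing $v$.

Give the vertices independent uniform labels in $[0,1]$, and reveal the $M(v)$ in decreasing order of label. We learn nothing at $v$ unless $v$ comes first in $M(v)$. In that case $M(v)$ is \emph{available}, meaning disjoint from the edges already revealed. By Gibbs' inequality, the conditional entropy at $v$ is at most
\[
\E\,1_{\{v\text{ first in }M(v)\}}\Big(\log\sum_{\text{available }e\ni v}q_e-\log q_{M(v)}\Big).
\]
Given $M$ and the label $x$ of $v$, the indicator is $1$ with probability $x^{k-1}$. Given this too, an edge $e\ni v$ which meets $k$ different edges of $M$ is available with probability $x^{k(k-1)}$. Let $b_v$ be the total $q$-weight of the other edges at $v$. By \eqref{codegree}, $\sum_vb_v=O(\beta dn)$. Jensen's inequality and the substitution $y=x^k$ give
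\[
\log Z(X)\le\frac1k\sum_{v\in X}\E\int_0^1\log\left(b_v+y^{k-1}q(v)\right)dy-\frac1D\sum_ea_e\log q_e.
\]
Now use $\log t\le\log t_0+t/t_0-1$ with $t_0=D\max\{y,\beta^{1/k}\}^{k-1}$. The integral is at most
\[
\log(D/\ee^{k-1})+O(\beta^{1/k})+q(v)/D+\beta^{1/k-1}b_v/D-1,
\]
so
\[
\log Z(X)\le\frac{|X|}k\Big(\log\frac D{\ee^{k-1}}-1\Big)+\frac1D\sum_e(q_e-a_e\log q_e)+O(\beta^{1/k}n).
\]
Finally $q_e-a_e\log q_e\le1-\frac1{10}\min\{1,(a_e-1)^2\}$, as one checks separately for $a_e$ below, in and above $[1/2,2]$.
\end{proof}

\section{Major arcs for a square root}\label{sec:major}

In this section we prove Proposition~\ref{remove}. Fix an $\alpha$-rich set $U$. Choose a uniformly random perfect matching of $U$, keep each of its edges independently with probability $1/2$, and let $X$ be the set they cover. The law of $X$ is
\begin{equation}\label{nu}
\nu(X)=2^{-|U|/k}\,\frac{Z(X)Z(U\sm X)}{Z(U)}.
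\end{equation}
Put $D=2^{1-k}d$ and $L(X)=\log Z(X)-\frac{|X|}k\log D$. For a parameter $\tau\in[-1,1]$ define
\[
\psi(X)=\nu(X)^{1/2}\ee^{i\tau L(X)},\qquad\rho(T)=\sum_{T\subset X\subset U}\psi(X)\overline{\psi(X\sm T)},
\]
with $\psi(X)=0$ if $\nu(X)=0$. The phase will let us compare $Z(X\sm T)$ with $Z(X)$, which $\nu$ alone does not do. We first compute $\rho$ on edges.

\begin{lemma}\label{edges}
Uniformly in $\tau$, the quantity $|E|^{-1}\sum_{e\in E(U)}\rho(e)-2^{-k}$ is negligible.
\end{lemma}

\begin{proof}
In this proof, $A\approx B$ means that $A/B-1$ is negligible. Whichever perfect matching of $U$ is chosen, \eqref{codegree} shows that all but a negligible proportion of $E$ lies in $U$ and meets $k$ different edges of the matching. Therefore
\[
m:=\E|E(X)|\approx2^{-k}|E|\approx D|U|/(2k)=D\,\E|X|/k.
\]
The entropy $-\E\log\nu(X)$ is at most $|U|\log2$. By \eqref{nu}, symmetry and richness, this gives
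\[
2\,\E\log Z(X)\ge\log Z(U)-\frac{k-1}k|U|\log2\ge\frac{|U|}k\log\frac D{\ee^{k-1}}-n^{1-\alpha}.
\]
Comparing with Lemma~\ref{entropy}, we find that
\begin{equation}\label{flat}
\frac1m\,\E\sum_{e\in E(X)}\min\{1,(a_e(X)-1)^2\}\quad\text{is negligible}.
\end{equation}

On the set of pairs $(X,e)$ with $X\subset U$ and $e\in E(X)$, consider the three measures
\[
\mu=\nu(X),\qquad\mu'=\nu(X\sm e),\qquad\lambda=D\,2^{-|U|/k}\,\frac{Z(X\sm e)Z(U\sm X)}{Z(U)}.
\]
The involution $(X,e)\mapsto((U\sm X)\cup e,e)$ exchanges $\mu$ with $\mu'$ and preserves $\lambda$. The total masses are $m$, $m$ and $D\,\E|X|/k\approx m$.

By \eqref{flat} there is a negligible $\delta$ such that the set $\mathcal A$ of pairs with $\nu(X)>0$ and $|a_e(X)-1|\le\delta$ has $\mu(\mathcal A)\approx m$. On $\mathcal A$ we have $\lambda=a_e(X)\mu$, so $\lambda(\mathcal A)\approx m$. If $\mathcal A'$ is the image of $\mathcal A$ under the involution, it follows that $\lambda(\mathcal A\cap\mathcal A')\approx m$.

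On $\mathcal A\cap\mathcal A'$ both $\mu$ and $\mu'$ are $(1+O(\delta))\lambda$. So is $\psi(X)\overline{\psi(X\sm e)}$, because $L(X)-L(X\sm e)=-\log a_e(X)$. The remaining pairs therefore carry a negligible proportion of $\mu$ and of $\mu'$, and on them we use $|\psi(X)\psi(X\sm e)|\le\mu+\mu'$.
\end{proof}

We now pass to the torus $(S^1)^U$. By Parseval's identity, the squared modulus of
\[
\widehat\psi(\zeta)=\sum_{X\subset U}\psi(X)\overline{\zeta(X)}
\]
is a probability density with respect to Haar measure. Let $\zeta$ be a random point with this density. Expanding the square gives
\begin{equation}\label{moments}
\E\,\zeta(T)=\rho(T)\qquad(T\subset U).
\end{equation}
Given all the other coordinates, $\zeta_v$ has density proportional to $|A+B\overline{\zeta_v}|^2$ for some $A,B\in\C$. Hence
\begin{equation}\label{half}
\big|\E[\zeta_v\mid\zeta_w:w\ne v]\big|=\frac{|AB|}{|A|^2+|B|^2}\le\frac12.
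\end{equation}

If the coordinates were independent, then \eqref{half} would give $|\rho(e)|\le2^{-k}$, and Lemma~\ref{edges} would say that equality nearly holds. This would force $v\mapsto2\,\E\zeta_v$ to be close to a character. In this sense all the mass of $\widehat\psi$ lies on major arcs.

To obtain enough independence we condition on a few random coordinates. This is the correlation rounding of \cite{RT12}; Brand\~ao and Harrow~\cite{BH16} use it in a similar way to approximate quantum states by product states.

\begin{lemma}\label{pin}
Let $T$ be an $s$-diffuse random subset of $U$. There is a random function $g\colon U\to\C$, independent of $T$, such that $|g|\le1$ and $\E_T|2^{|T|}\rho(T)-\E_g\,g(T)|$ is negligible.
\end{lemma}

\begin{proof}
Take $T$ independent of $\zeta$. For $R\subset U$ put $m_v^R=\E[\zeta_v\mid\zeta_w:w\in R]$ and $F_v(R)=\E|m_v^R|^2\in[0,1]$. For $R\subset R^+$ we have
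\[
F_v(R^+)-F_v(R)=\E|m_v^{R^+}-m_v^R|^2\ge0.
\]
Let $p=n^{-c/(8s)}$ and $J=\lfloor p^{-1/2}\rfloor$. By the pigeonhole principle there is $j<J$ such that, if $R$ is the union of $j$ independent $p$-random subsets of $U$ and $R'$ is one more, then
\begin{equation}\label{increment}
\sum_v\PP(v\in T)\,\E\big[F_v(R\cup R')-F_v(R)\big]\le s/J.
\end{equation}

Let $T_v$ have the law of $T\sm\{v\}$ given $v\in T$, and put $\kappa_v=\max_y\PP(y\in T_v)$. The law of $R'\cup T_v$ has density $\E_{T_v}p^{-|T_v|}1_{T_v\subset R'}$ with respect to that of $R'$. If $T_v'$ is an independent copy of $T_v$, the second moment of this density is
\[
\E\,p^{-|T_v\cap T_v'|}\le1+sp^{-s}\kappa_v.
\]
So the two laws are within $(sp^{-s}\kappa_v)^{1/2}$ in total variation. By diffuseness and Cauchy--Schwarz,
\[
\sum_v\PP(v\in T)(sp^{-s}\kappa_v)^{1/2}\le s(p^{-s}n^{-c/4})^{1/2}=sn^{-c/16}.
\]
We may therefore replace $R'$ by $R'\cup T_v$ in \eqref{increment} at negligible cost, and then discard $R'$ by monotonicity. Thus
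\begin{equation}\label{decouple}
\E\sum_{v\in T}\big|m_v^{R\cup(T\sm\{v\})}-m_v^R\big|^2\quad\text{is negligible}.
\end{equation}

Now replace the factors of $\zeta(T)$ by the $m_v^R$, one at a time. When $\zeta_v$ is replaced, all the other factors are bounded by $1$ and determined by the coordinates in $R\cup(T\sm\{v\})$. So the expectation changes by at most $\E|m_v^{R\cup(T\sm\{v\})}-m_v^R|$. By \eqref{moments} and \eqref{decouple}, $\E_T|\rho(T)-\E\prod_{v\in T}m_v^R|$ is negligible.

Set $g(v)=2m_v^R$ for $v\notin R$ and $g(v)=0$ for $v\in R$. Then $|g|\le1$ by \eqref{half}. The probability that $R$ meets $T$ is at most $sJp$, which is negligible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{remove}]
We may assume $s\ge2k^2$, so that a uniformly random element of $E(U)$ is $s$-diffuse. By convexity, so is its equal mixture with $T$. Apply Lemma~\ref{pin} to this mixture, and extend $g$ by zero outside $U$.

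By Lemma~\ref{edges}, the nonnegative quantity $1-\Re\,\E_{e\in E}\,g(e)$ has negligible expectation. Since $|z-1|^2\le2(1-\Re z)$ for $|z|\le1$, Markov's inequality shows that with probability $1-o(1)$ the average $\E_{e\in E}|g(e)-1|^2$ is negligible.

Suppose this happens, and write $g=|g|\chi$ with $\chi\colon V\to S^1$. For $v\in e$ we have
\[
|\chi(e)-1|\le2|g(e)-1|\qquad\text{and}\qquad1-|g(v)|\le|g(e)-1|.
\]
So $\E_{e\in E}|\chi(e)-1|$ and $\|g-\chi\|_2$ are negligible. As $\eps$ is small, stability gives a character $\chi_0$ with $\|g-\chi_0\|_2\le2\eps$. Since $T$ is null, \eqref{sample} gives
\[
\E_T|g(T)-1|\le\E_T\sum_{v\in T}|g(v)-\chi_0(v)|\le2\eps\sqrt s.
\]
Returning to Lemma~\ref{pin}, we conclude that $\Re\,\E_T\,2^{|T|}\rho(T)\ge1/2$ for every $\tau\in[-1,1]$.

Average over $\tau$, and write $\Delta_X=L(X)-L(X\sm T)$. For some value of $T$ we get
\[
\sum_{X\supset T}\sqrt{\nu(X)\nu(X\sm T)}\;\frac{\sin\Delta_X}{\Delta_X}\ge2^{-s-1},
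\]
where terms with a vanishing square root are omitted. The terms with $|\Delta_X|>2^{s+2}$ contribute at most $2^{-s-2}$. By Cauchy--Schwarz, the sets $X$ in the other terms have total $\nu$-measure at least $4^{-s-2}$. Each of them has $Z(X\sm T)\ge n^{-O(1)}Z(X)$. Hence
\[
2^{|U\sm T|/k}Z(U\sm T)=\sum_{T\subset X\subset U}Z(X\sm T)Z(U\sm X)\ge n^{-O(1)}\,2^{|U|/k}Z(U).\qedhere
\]
\end{proof}

\section{Inserting a null set}\label{sec:insert}

To \emph{branch} from a set $S\subset V$ is to choose, independently for each $h\in S$, a uniformly random edge $e_h\ni h$, and to form $S'=\bigcup_{h\in S}(e_h\sm\{h\})$. If $|S|=O(1)$ then by \eqref{codegree}, with probability $1-O(\beta)$, the sets $e_h\sm\{h\}$ are pairwise disjoint and avoid any prescribed set of size $O(1)$. The \emph{intensity} of a random set $S$ is the function $x\mapsto n\,\PP(x\in S)$.

\begin{lemma}\label{branch}
Let $S$ be a random set of size $O(1)$ with intensity $f$, and let $f'$ be the intensity of $S'$. Then
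\[
\|f'\|_2=O(1+\beta\|f\|_2),\qquad\sum_x\max_{y\ne x}\PP(x,y\in S')=O\big(\beta^{1/2}(1+\|f\|_2^2)\big).
\]
In particular, if $\|f\|_2\le n^{c/10}$ then $S'$ is $O(1)$-diffuse, even after conditioning on an event of probability at least $1/4$.
\end{lemma}

\begin{proof}
We have $f'\le kPf$ and $\|f\|_1=O(1)$, so the first bound follows from \eqref{expander}.

For the second, suppose first that $x$ and $y$ come from different $h$. Given $S$ and the edge producing $x$, the chance that another edge produces $y$ is $O(\beta)$. So this case contributes $O(\beta)$ to the sum. Now suppose they come from the same $h$. Those $h$ with $f(h)\le\beta^{-1/2}$ contribute $O(\beta^{-1/2}d(x,y)/(nd))=O(\beta^{1/2}/n)$ to each probability. The other $h$ contribute at most $k\sum_{f(h)>\beta^{-1/2}}f(h)/n\le k\beta^{1/2}\|f\|_2^2$ to the whole sum.
\end{proof}

Put $\ell=\lceil1/c\rceil$. A fixed set of size $O(1)$ has intensity of norm $O(n^{1/2})$, so $\ell$ rounds of branching bring the norm down to $O(1)$. This lets us replace any vertex by well-spread ones, modulo $\Lambda$.

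\begin{lemma}\label{substitute}
There is $s_0=s_0(k,c)$ with the following property. For each set $S$ of at most $k$ vertices there are disjoint random sets $Y(v)$, $v\in S$, such that $1_{Y(v)}-1_v$ is always a sum of at most $s_0$ vectors $\pm1_e$. Their union is $s_0$-diffuse, even after conditioning on an event of probability at least $1/2$.
\end{lemma}

\begin{proof}
Branch $2\ell$ times from $S$, and condition on the sets $e_h\sm\{h\}$ being pairwise disjoint in each round. Let $Y(v)$ be the set of descendants of $v$ in the last round. Each round negates the indicator of the descendants of $v$ and adds $O(1)$ edges to it. Diffuseness follows from Lemma~\ref{branch}.
\end{proof}

We call $Y(v)$ a \emph{substitute} for $v$. To insert a block we branch in a similar way, but alternate with the edges of a matching. The law of $T$ in Proposition~\ref{remove} must be fixed before the matching is chosen, so we first freeze a small part of the matching and alternate only with that.

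\begin{proof}[Proof of Proposition~\ref{insert}]
Richness is preserved when $\alpha$ decreases, so we may take $\alpha$ small in terms of $k$, $c$ and $b$. Fix a block $S_0$. Given a perfect matching $M$ of $U$, call the blocks and the edges of $M$ \emph{parts}. They partition $V$ into null sets.

We explore as follows, starting with $S_0$ as the only \emph{opened} part. In round $i=1,\dots,\ell$, branch from $S_{i-1}$. If the sets $e_h\sm\{h\}$ overlap, or one of them meets an opened part, the exploration fails and we set $S_i=\dots=S_\ell=\emptyset$. Otherwise open every part meeting $S_{i-1}'$, and let $S_i$ consist of the vertices of these parts outside $S_{i-1}'$.

After a successful round $i$, the chosen edges form a matching which covers exactly the opened parts, less $S_i$. At most $s_1=s_1(k,c,b)$ parts are ever opened, and failure has probability $O(\beta)$. Since parts have size at most $b$, the intensity of $S_i$ has norm at most $b$ times that of $S_{i-1}'$. By Lemma~\ref{branch}, the intensity of $S_\ell$ has norm $O(1)$, uniformly in $M$.

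Now let $M$ be uniformly random, put $\eta=n^{-\alpha}$, and let $M_0$ be an $\eta$-random subset of $M$. Let $q(M,M_0)$ be the probability that the exploration succeeds and opens no edge outside $M_0$. Then $\E q\ge\eta^{s_1}/2$, so $q\ge\eta^{s_1}/4$ with probability at least $\eta^{s_1}/4$.

Put $U'=U\sm V(M_0)$. With probability $1-\ee^{-\Omega(\eta n)}$ we have
\[
|V(M_0)|\le2\eta n\qquad\text{and}\qquad Z(U')\ge n^{-3\eta n}Z(U),
\]
in which case $U'$ is $\alpha/2$-rich. The first bound is Chernoff's. For the second, at most $n^{2\eta n}$ matchings satisfy the first, and each occurs as $M_0$ with probability at most $Z(U')/Z(U)$. Call $M_0$ \emph{good} if $U'$ is $\alpha/2$-rich and $q(M,M_0)\ge\eta^{s_1}/4$ for some $M\supset M_0$. Then $M_0$ is good with probability at least $\eta^{s_1}/8$.

Fix a good $M_0$ and a corresponding $M$, and condition the exploration on the event defining $q$. The intensity of $S_\ell$ now has norm $O(\eta^{-s_1})\le n^{c/10}$. Branch once more and put $T=S_\ell'$. By Lemma~\ref{branch} and \eqref{sample}, with probability $1-o(1)$ the new sets $e_h\sm\{h\}$ are disjoint and $T\subset U'$. Condition on this too. Then $T$ is $O(1)$-diffuse, and all the chosen edges together form a matching $F$ with
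\begin{equation}\label{cover}
V(F)=B\sqcup V(N)\sqcup T,
\end{equation}
where $B\supset S_0$ is the union of the opened blocks and $N\subset M_0$ is the set of opened edges. In particular $T$ is null. By Proposition~\ref{remove}, some outcome $(F,B,N,T)$ satisfies
\begin{equation}\label{goodoutcome}
Z(U\sm V(M_0)\sm T)\ge n^{-O(1)}Z(U\sm V(M_0)).
\end{equation}

There are only $n^{O(1)}$ possible outcomes. So a single one serves for a family $\mathcal M$ of matchings $M_0$ of total probability $n^{-O(1)}$. For any $X$, summing over all matchings $M_0$ in $X$, we have
\begin{equation}\label{thinning}
Z(X)=\sum_{M_0}\eta^{|M_0|}(1-\eta)^{|X|/k-|M_0|}Z(X\sm V(M_0)).
\end{equation}
For $X=U$, the terms with $M_0\in\mathcal M$ sum to at least $n^{-O(1)}Z(U)$. Compare them with the terms indexed by $M_0\sm N$ for $X=U^*:=U\sm V(N)\sm T$. Neither exponent increases, so \eqref{goodoutcome} gives $Z(U^*)\ge n^{-O(1)}Z(U)$. By \eqref{cover}, adding $F$ to a perfect matching of $U^*$ gives one of $U\cup B$.
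\end{proof}

\section{Short integer solutions}\label{sec:short}

To prove Proposition~\ref{short} we move the problem onto a small set of vertices, solve it there over $\R$, and round. The rounding uses the Gaussian method of Banaszczyk~\cite{Ban95}, in the form given by Peikert~\cite{Pei08}.

\begin{lemma}\label{lattice}
Let $K\subset\R^m$ be a lattice, not necessarily of full rank, and let $K^*$ be its dual in its span. If no nonzero $\xi\in K^*$ has $|\xi|_\infty\le\gamma$, then for each $x$ in the span there is $y\in K$ with $|y-x|_1=O(\gamma^{-1}m\sqrt{\log 6m})$.
\end{lemma}

\begin{proof}
Let $t\ge t_0=\gamma^{-1}\sqrt{\log6m}$ and $\varphi(\xi)=\exp(-\pi t^2|\xi|_2^2)$, and write $\varphi(A)=\sum_{\xi\in A}\varphi(\xi)$. Poisson summation gives $\varphi(K^*+z)\le\varphi(K^*)$ for all $z\in\R^m$. If $|\xi_i|>\gamma$, then moving $\xi_i$ towards zero by $\gamma$ multiplies $\varphi(\xi)$ by at least $\exp(\pi t^2\gamma^2)\ge6m$. Summing over $i$ and the sign of $\xi_i$ gives $\varphi(K^*\sm\{0\})\le\varphi(K^*)/3$, so $\varphi(K^*\sm\{0\})\le1/2$.

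By Poisson summation again,
\[
\Theta(t):=\sum_{y\in K}\exp(-\pi|y-x|_2^2/t^2)=(1\pm\tfrac12)\,t^{\operatorname{rank}K}/\det K.
\]
Thus $\Theta(2t_0)\le3\cdot2^m\Theta(t_0)$. Some single term obeys the same inequality, and for that term $|y-x|_2=O(t_0\sqrt m)$.
\end{proof}

Call a vector \emph{short} if it is a sum of $O(1)$ vectors $\pm1_e$. For each $v$, let $Y(v)$ be the random substitute given by Lemma~\ref{substitute} with $S=\{v\}$. By \eqref{sample} it has $\Omega(n)$ pairwise disjoint values. Put $\sigma=1/(2s_0)$. An $n^{-\sigma}$-random set contains each of these values with probability at least $n^{-1/2}$. So we can fix $R\subset V$, with $|R|\le2n^{1-\sigma}$, which contains a value $Y_v$ of $Y(v)$ for every $v\in V$.

Define a homomorphism $\Phi\colon\Z^V\to\Z^R\subset\Z^V$ by $\Phi(1_v)=1_{Y_v}$. Each $1_v-\Phi(1_v)$ is short. Put $m=\lfloor n^{1-\sigma/2}\rfloor$ and $\gamma=n^{-2\eps}$.

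\begin{lemma}\label{generators}
There is a set $\mathcal G\subset\Z^R$ of $O(m)$ short vectors, whose real span contains $\Phi(\Lambda)$, with the following property. If $\theta\in\R^R$ and $\theta\cdot g$ is within $\gamma$ of an integer for all $g\in\mathcal G$, then $\theta=\theta'+\theta''$, where $\theta'$ has integer inner product with all of $\Lambda\cap\Z^R$ and $|\theta''|_\infty=O(\eps)$.
\end{lemma}

\begin{proof}
Choose a probability measure $\mu$ on $R$ with
\[
\mu(v)\ge\frac1{2|R|}\qquad\text{and}\qquad\mu(v)\ge\frac{|\{x:v\in Y_x\}|}{2s_0n}.
\]
Let $\mathcal G$ consist of the following vectors:
\begin{enumerate}
\item at most $|R|$ vectors $\Phi(1_e)$ which span $\Phi(\Lambda)$ over $\R$;
\item $m$ independent samples of $\Phi(1_e)$, with $e$ a uniformly random edge;
\item $m$ independent samples of $1_v-\Phi(1_Y)$, with $v\sim\mu$ and $Y\sim Y(v)$.
\end{enumerate}
Say that $\theta$ \emph{passes} $g$ if $\theta\cdot g$ is within $2\gamma$ of an integer. After reducing modulo $1$ and rounding to multiples of $1/n$, it is enough to treat those $\theta$, in a grid of $n^{|R|}$ points, which pass every $g\in\mathcal G$. All the union bounds below succeed with probability $1-o(1)$.

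Put $\chi(x)=\exp(2\pi i\,\theta\cdot1_{Y_x})$ for $x\in V$. By a union bound over the grid, any $\theta$ passing the vectors (2) passes $\Phi(1_e)$ for all but a proportion $O(|R|\log n/m)$ of edges. Then $\E_{e\in E}|\chi(e)-1|\le n^{-\eps}$. For each grid point with this last property, fix in advance a character $\chi_0$ with $\|\chi-\chi_0\|_2\le\eps$, and put
\[
h(v)=|\ee^{2\pi i\theta_v}-\chi_0(v)|\qquad(v\in R).
\]
It suffices to show that $h(v)=O(\eps)$ for every $v\in R$, for then we may take $\theta'$ near $\theta$ with $\ee^{2\pi i\theta'_v}=\chi_0(v)$.

A character takes the same value on a vertex as on its substitutes. So if $\theta$ passes $1_v-\Phi(1_Y)$, then
\begin{equation}\label{selfcorrect}
h(v)\le\eps+\sum_{x\in Y}|\chi(x)-\chi_0(x)|\le\eps+\sum_{x\in Y}\sum_{y\in Y_x}h(y).
\end{equation}
Put $t_0=\eps(1+2\sqrt{s_0})$, $t_{j+1}=\eps+s_0^2t_j$ and $S_j=\{v:h(v)>t_j\}$. For $v\in S_0$, the first inequality in \eqref{selfcorrect} is false with probability at least $1/2$ over $Y$, by \eqref{sample}. Another union bound over the grid shows that if $\theta$ passes the vectors (3), then $\mu(S_0)=O(|R|\log n/m)=o(1)$.

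Next consider nonempty sets $A'\subset A\subset R$ with
\[
\mu(A)\le1/(8s_0^2)\qquad\text{and}\qquad\mu(A')\ge8|A|\log n/m.
\]
At most $n/(4s_0)$ of the sets $Y_x$ meet $A$. So with probability at least $\mu(A')/2$, a sample in (3) has $v\in A'$ and $Y_x\cap A=\emptyset$ for all $x\in Y$. The chance that no sample does so is at most $n^{-4|A|}$, and there are at most $(2n)^r$ pairs with $|A|=r$. We may therefore assume that every such pair has such a sample.

By \eqref{selfcorrect}, there is no such sample for $A=S_j$ and $A'=S_{j+1}$. Consequently
\[
\mu(S_{j+1})\le8|S_j|\log n/m\le16\mu(S_j)|R|\log n/m\le n^{-\sigma/3}\mu(S_j).
\]
So $S_j$ is empty for some $j=O(1)$, and $h\le t_j=O(\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{short}]
Put $w=\Phi(u)\in\Lambda\cap\Z^R$. Then $u-w$ is a sum of $O(|u|_1)$ vectors $\pm1_e$, and $|w|_1=O(|u|_1)$. Let $A$ be the matrix whose columns are the elements of $\mathcal G$, so that $w$ lies in its real image. As $\eps$ is small, the vector $\theta''$ in Lemma~\ref{generators} has $|\theta''|_\infty\le1$ and $|A^T\theta''|_\infty\le1/4$. We apply that lemma three times.

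First, suppose $A^T\theta$ is integral. Then so is $A^T\theta''$, which must be zero. Hence $\theta\cdot w=\theta'\cdot w\in\Z$. By duality, $Ay=w$ has an integer solution $y_0$.

Second, suppose $|A^T\theta|_\infty\le\gamma$. Then the integer vector $A^T\theta'$ is zero, so $|\theta\cdot w|=|\theta''\cdot w|\le|w|_1$. By linear programming duality, $Ay=w$ has a real solution $y_*$ with $|y_*|_1\le|w|_1/\gamma$.

Third, let $K=\Z^{\mathcal G}\cap\ker A$. Its dual is the orthogonal projection of $\Z^{\mathcal G}$ onto $\ker A$, so each $\xi\in K^*$ has the form $\omega-A^T\theta$ with $\omega$ integral. Suppose $|\xi|_\infty\le\gamma$. Then the lemma applies to $\theta$, and the integer vector $\omega-A^T\theta'=\xi+A^T\theta''$ must be zero. So $\xi$ lies in both $\ker A$ and the image of $A^T$, and $\xi=0$.

Lemma~\ref{lattice}, applied to $y_*-y_0$, now gives an integer solution of $Ay=w$ with
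\[
|y|_1=O\big(n^{2\eps}(n^{1-a}+n^{1-\sigma/2}\sqrt{\log n})\big).
\]
The elements of $\mathcal G$ are short, so we may take $a'=\min\{a/2,\sigma/4\}$.
\end{proof}

\section{End of the argument}

\begin{proof}[Proof of Theorem~\ref{main}]
We have seen that \eqref{local} is necessary. The upper bound in \eqref{count} is Lemma~\ref{entropy} with $X=V$ and $D=d$.

Assume \eqref{local}. Let $U$ be the $a$-rich set of Proposition~\ref{start}, and put $W=V\sm U$. Both $U$ and $V$ are null, so $W$ is null. By Proposition~\ref{short} there are multisets $E^-$ and $E^+$ of at most $n^{1-a'}$ edges, where $a'<a$, such that
\begin{equation}\label{signed}
1_W+\sum_{e\in E^-}1_e=\sum_{e\in E^+}1_e.
\end{equation}
We will modify $U$ at most $2n^{1-a'}$ times. Each modification removes $O(1)$ vertices or none, and lowers $\log Z(U)$ by at most $O(\log n)$. So by induction $U$ stays $a'/2$-rich.

Take the edges $e\in E^-$ in turn. Let $T$ be the union of the substitutes given by Lemma~\ref{substitute} with $S=e$, conditioned on $T\subset U$. By \eqref{sample} this event has probability $1-o(1)$. So $T$ is null and $s_0$-diffuse, and Proposition~\ref{remove} lets us remove some value of it from $U$.

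At this point each occurrence of a vertex $v$ on the left of \eqref{signed} is represented by a set congruent to $v$ modulo $\Lambda$: either $\{v\}\subset W$ or a substitute. These sets partition $V\sm U$. Pair the occurrences of each vertex on the left with its occurrences on the right. For each $e\in E^+$, the union of the $k$ sets representing its vertices is null and has size at most $ks_0$. Thus $V\sm U$ is partitioned into $|E^+|$ blocks.

At most $|E^+|$ applications of Proposition~\ref{insert} now lead to $U=V$. So $V$ is $a'/2$-rich, which gives the lower bound in \eqref{count}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pseudo}]
Take $\eps<1/(2\sqrt{s_0})$ small enough for Theorem~\ref{main}, then a large integer $L$, and then $\eta<\min\{\eps,L^{-3}\}$. Suppose $\E_{e\in E}|\chi(e)-1|\le n^{-\eps}$. Cut $S^1$ into $L$ equal arcs, and call an arc popular if $\chi$ maps at least $\eta n$ vertices into it.

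Fewer than $n^{-\eta}|E|$ edges have $|\chi(e)-1|>1/L$. So if $z$ and $z'$ are midpoints of popular arcs, the hypothesis gives $z^{k-1}z'=1+O(1/L)$. Taking $z'=z$ first, we see that all these midpoints are within $O(1/L)$ of a single $k$th root of unity $\omega$. Hence $\|\chi-\omega\|_2=O(1/L)\le\eps$. The constant $\omega$ is a character, so $H$ is $\eps$-stable.

If $\chi$ is itself a character, then Lemma~\ref{substitute} and \eqref{sample} give $|\chi(v)-\omega|\le\eps\sqrt{s_0}$ for every $v$. So $|\chi(v)/\chi(v')-1|<1$ for all $v,v'$. The same holds for every power of $\chi$, so $\chi$ is constant. Thus \eqref{local} says only that $k\mid n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{linear}]
Regard $\Gamma$ as the edge set of a $k$-partite hypergraph on $k$ copies of $G$. It is regular of degree $|\Gamma|/N$, and $P$ annihilates functions with mean zero on each part, so it is an expander. Each perfect matching gives $N!$ tuples of bijections.

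Suppose $\chi=(\chi_1,\dots,\chi_k)$ has $\E_{e\in\Gamma}|\chi(e)-1|=o(1)$. For $j\ne i$, the kernel in $\Gamma$ of the $j$th coordinate projects onto the $i$th. Applying Cauchy--Schwarz along these $k-1$ kernels bounds $|\E_{e\in\Gamma}\chi(e)|$ by the Gowers norm $\|\chi_i\|_{U^{k-1}}$. Eisner and Tao~\cite{ET12} proved, uniformly over finite abelian groups, that a function bounded by $1$ with $U^{k-1}$ norm $1-o(1)$ is within $o(1)$ in $L^1$ of $\ee^{2\pi iQ}$ for a polynomial $Q$ of degree at most $k-2$. Let $Q_i$ be the polynomial for $\chi_i$.

Then $Q(x)=\sum_iQ_i(x_i)$ is a polynomial on $\Gamma$ with $\|\ee^{2\pi iQ}-1\|_2=o(1)$. It must be constant, because differentiating at most doubles this distance and a nonconstant linear phase is at distance $\sqrt2$ from $1$. Adjusting $Q_1$ by a constant $o(1)$ gives a character, so the hypergraph is stable.

The same Cauchy--Schwarz inequality shows that the components of a character have $U^{k-1}$ norm $1$, so they are polynomial phases of degree at most $k-2$. Thus \eqref{local} is the condition in the statement.
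\end{proof}

\begin{remark}\label{hp}
For toroidal queens take $G=\Z/N\Z$ and $\Gamma=\{(x,y,x+y,x-y)\}$. If $\gcd(N,6)=1$, every quadratic $Q\colon G\to\R/\Z$ has $\sum_xQ(x)=NQ(0)$, so there is no obstruction. We recover the count $((1+o(1))N/\ee^3)^N$ of \cite{BK21}.

For any finite group $G$, consider the triples with $xyz=1$. By Parseval, $|\E\,\chi_1(x)\chi_2(y)\chi_3(z)|$ is at most the largest operator norm of a Fourier coefficient of $\chi_i$, and at an irreducible representation of dimension $r$ this norm is at most $r^{-1/2}$. So if the average is near $1$, each $\chi_i$ is near a constant multiple of a homomorphism $G\to S^1$, and the three homomorphisms must agree. Hence large group tables are stable, and \eqref{local} says that the product of all elements of $G$ lies in $[G,G]$. This is the Hall--Paige condition.
\end{remark}

\end{document}
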